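\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\qed}{\hfill $\Box$ \bigbreak}
\newenvironment{proof}{\noindent{\bf Proof.~}}{\qed}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1.~}}{\qed}
\def\cF{{\cal F}}
\def\cS{{\cal S}}
\def\cT{{\cal T}}

\begin{document}

\title{Optimal Ancestry Labeling Schemes for Forests of Every Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An {\em ancestry labeling scheme} names the nodes of a rooted forest so that two names suffice to decide whether one node is an ancestor of the other. For forests with $n$ nodes and depth at most $d$, Fraigniaud and Korman obtained labels of $\log n+2\log d+O(1)$ bits. We determine the dependence on the depth over the whole range $2\le d\le n$. The optimal label size is
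\[
\log n+\max\{\log\log d,\ (\varphi+o(1))\log\log s\}+O(1),
\]
where $s=\max\{2,\,d-\log^*n\}$, $\varphi=1.618\ldots$ is the golden ratio, and $o(1)$ tends to zero as $s$ grows. There is thus a transition at depth about $\log^*n$. For $d\le\log^*n$, the optimum is $\log n+\log\log d$, up to an absolute additive constant. For $d\ge2\log^*n$, the coefficient of $\log\log d$ is $\varphi$.
\end{abstract}

\section{Introduction}

\subsection{Background}

A structural query on an XML document often reduces to asking whether one node of a tree lies above another. An index can answer this without reading the document if the nodes carry suitable labels. Since $\log n$ bits are needed just to tell $n$ nodes apart, the question is how many further bits ancestry requires.

Labeling each node by the interval of its descendants in a depth-first traversal uses $2\log n$ bits \cite{KNR92}. This was reduced to $\log n+O(\sqrt{\log n})$ by Abiteboul et al.\ \cite{AAKMT06}, to $\log n+4\log\log n+O(1)$ by Fraigniaud and Korman \cite{FK16}, and to $\log n+2\log\log n+O(1)$ by Dahlgaard, Knudsen and Rotbart \cite{DKR15}. Alstrup, Bille and Rauhe \cite{ABR05} proved a lower bound of $\log n+\log\log n-O(1)$.

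XML trees tend to be shallow. This led Fraigniaud and Korman \cite{FK09} to study forests of depth at most $d$, for which they gave a scheme of size $\log n+2\log d+O(1)$. The argument of \cite{ABR05} gives the lower bound $\log n+\log\log d-O(1)$ for these forests. The published bounds therefore place the second term between $\log\log d$ and $2\min\{\log d,\log\log n\}$.

\subsection{Other related work}

Adjacency in forests can be decided from labels of $\log n+O(1)$ bits \cite{ADK17}. For routing in trees, the upper bound $\log n+O((\log\log n)^2)$ of \cite{GJL21} was recently matched by Li \cite{Li26}. Consistent ancestry schemes correspond to universal posets \cite{FK16}.

We use several known ideas. Rounding intervals at the price of unused positions comes from \cite{FK09,DKR15}, and heavy paths from \cite{ST83}. Lemma~\ref{lem:vectors} is a form of the construction of Ruzsa--Szemer\'edi graphs by Fischer et al.\ \cite{F02}. Lemma~\ref{lem:coins} was suggested by the set families with many partitions studied by Kane and Tao \cite{KT17}. Our lower bound, like Li's, uses random trees whose probability of being labeled is small enough for a union bound over labels. It also uses a fingerprint argument in the style of Kleitman and Winston \cite{KW82}.

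\subsection{Our contributions}

Let $\Lambda(n,d)$ be the least number of distinct labels in an ancestry scheme for forests with at most $n$ nodes and depth at most $d$. Put $\varphi=(1+\sqrt5)/2$ and $s=\max\{2,d-\log^*n\}$. We prove that for every $\eta>0$ there are $c_\eta,C_\eta>0$ such that, for all $2\le d\le n$,
\[
c_\eta\,n\left(\log d+(\log s)^{\varphi-\eta}\right)\ \le\ \Lambda(n,d)\ \le\ C_\eta\,n\left(\log d+(\log s)^{\varphi+\eta}\right).
\]
The two bounds are Theorems~\ref{thm:lower} and~\ref{thm:upper}. In particular, the optimal label size is
\[
\begin{array}{ll}
\log n+\log\log d+O(1)&\mbox{if } d\le\log^*n,\\[2pt]
\log n+(\varphi+o(1))\log\log d+O(1)&\mbox{if } d\ge2\log^*n.
\end{array}
\]
The term $2\log d$ of \cite{FK09} is thus reduced exponentially for all depths. The first line covers every fixed depth as $n$ grows, and its constant does not depend on $d$. The second includes unrestricted trees. There we determine the coefficient of the second term, but not the size of the $o(1)$.

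\section{Preliminaries}

Logarithms are binary, and $\log^*n$ is the number of times $\log$ must be applied to $n$ to reach a value at most $1$. Roots have depth $1$, and no node is its own ancestor. The {\em size} of a node is the number of nodes in its subtree. Let $\cF(n,d)$ be the family of rooted forests with at most $n$ nodes and depth at most $d$. There are at most $4^n$ rooted forests with at most $n$ nodes, up to isomorphism.

An {\em ancestry labeling scheme} for $\cF(n,d)$ consists of a marker, which labels the nodes of each forest, and a decoder, which decides from the labels of $u$ and $v$ whether $u$ is an ancestor of $v$. The decoder knows $n$ and $d$ but not the forest. Our lower bound holds for arbitrary decoders. The decoder of our upper bound runs in polynomial time, given tables of $(\log n)^{O(1)}$ bits that do not depend on the forest.

We use the theorem of \cite{FK09} in the form $\Lambda(n,d)=O(nd^2)$. We write $\theta=\varphi-1$, so that $\theta\varphi=1$ and $\theta^2=1-\theta$. Other notation is local to each section.

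\section{An ancestry labeling scheme for $\cF(n,d)$}\label{sec:upper}

This section proves the upper bound. Informally, many copies of one forest can be labeled so that the {\em difference} of two related labels identifies the forest, although neither label stores it. A node whose children are exponentially smaller than itself has many isomorphic subtrees, so this method applies below it. Along a path that never meets such a drop in size, it takes about $\log^*n$ steps to reach small subtrees. These have depth about $s$, and we label them by sets.

\begin{theorem}\label{thm:upper}
For every fixed $\eta>0$, we have $\Lambda(n,d)=O\big(n(\log d+(\log s)^{\varphi+\eta})\big)$.
\end{theorem}

\begin{lemma}\label{lem:vectors}
For all $Q,t\ge2$ there are an abelian group $G$ of order $(Qk)^k$, where $k=O(Q^2\log t)$, distinct elements $v_1,\dots,v_t$, and subsets $A_1,\dots,A_t$ of size $|G|/(2Q)$, with the following property. For each $T$, the sets $A_T+cv_T$, $0\le c<Q$, are disjoint, and points of two different such sets never differ by $ev_{T'}$ with $T'\ne T$ and $|e|<Q$.
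\end{lemma}

\begin{proof}
For a suitable even $k$, random vectors $v_T\in\{\pm1\}^k$ satisfy $|\langle v_T,v_{T'}\rangle|\le k/(2Q)$ for all $T\neq T'$, by Hoeffding's inequality. Let $G=\mathbb Z_{Qk}^k$ and $A_T=\{z:\langle z,v_T\rangle\bmod Qk\in[0,k/2)\}$. On $A_T+cv_T$ this inner product lies in $[ck,ck+k/2)$. Adding $ev_{T'}$ changes it by less than $k/2$.
\end{proof}

\begin{lemma}\label{lem:module}
For every $D\ge2$ there are a multiple $R=2^{D^{O(1)}}$ of $D$ and a scheme with $O(R\log D)$ labels that labels $R/D$ disjoint copies of any forest with at most $D$ nodes.
\end{lemma}

\begin{proof}
We first partition such a forest $T$ into chains. A {\em tail} is a maximal subtree that is a downward path and contains all descendants of its top node. In stage $i=0,1,\dots$, perform rounds $j=0,1,\dots$, each deleting all current tails with fewer than $2^{i+1}$ nodes, until there is none. The $n_{ij}$ tails deleted in one round form the {\em class} $(i,j)$. They are pairwise unrelated.

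Tails of class $(i,0)$ have at least $2^i$ nodes, so $\sum_i2^in_{i0}\le D$. The bottom node of a tail of class $(i,j+1)$ lost at least two children in round $j$. Hence $n_{ij}\le2^{-j}n_{i0}$, and only classes with $2^{i+j}\le D$ occur.

Apply Lemma~\ref{lem:vectors} with $Q=5D$ and one index for each forest. A label consists of a point of $G$, a class $(i,j)$, one of $\lceil D2^{-i-j/2}\rceil$ slots, and an offset in $[0,2^{i+1})$. There are $O(|G|D\log D)$ labels.

Take $D$ copies of $T$. Give each of their tails a color in $[0,Q)$ and a slot, so that these pairs are distinct and different classes use different colors. A nonempty class $(i,j)$ needs at most $2^{i-j/2}n_{i0}+1$ colors, so $5D$ colors suffice. For $z\in A_T$, label a tail of color $c$ by the point $z+cv_T$, its class and its slot, and number its nodes downward by the offsets. Using every $z\in A_T$, we label $R/D$ copies, where $R=D^2|A_T|=D|G|/10$.

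The decoder accepts a pair of labels if it is an ancestor--descendant pair in the labeling of some $T'$. Suppose that both labels of such a pair are also used for $T\ne T'$. If they are on one tail for $T'$, they are on one tail for $T$, in the same order. Otherwise they have different classes, and hence different colors for $T$, while their points differ by $ev_{T'}$ with $|e|<Q$. Lemma~\ref{lem:vectors} excludes this.
\end{proof}

The last ingredient is proved in Section~\ref{sec:sets}. It is needed only for bounded $L$, or for $L=O(\log\log^*d)$, when $d\le\log^*n$. In that case the family of all intervals of length at most $2^L$ can replace it.

\begin{lemma}\label{lem:sets}
There is a constant $C$ such that, for every $\eta>0$, all sufficiently large $L$ and every $N$, some family $\cS$ of at most $NL^{\varphi+\eta}$ nonempty subsets of $[0,N)$ has the following property. For every tree with $m\le2^L$ nodes and every interval $I\subseteq[0,N)$ of length $Cm$, the nodes can be mapped to members of $\cS$ contained in $I$ so that ancestry is strict containment.
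\end{lemma}

\begin{proofof}{Theorem~\ref{thm:upper}}
Let $D=d^4$ and take $R$ from Lemma~\ref{lem:module}. Put $X_0=\lfloor\log n\rfloor$ and $X_{k+1}=\lfloor\sqrt{\log X_k}\rfloor$. Let $k^*$ be the last index with $X_{k^*}\ge4^DR$, or $0$ if there is none. By induction, $X_k$ is at least the cube root of the $(k+1)$-fold logarithm of $n$, as long as the latter exceeds a constant. Hence
\[
s':=\max\{2,d-k^*\}\le s+\log^*d+O(1).
\]
Pad the forest to $n$ nodes and add a root of depth $0$. A subtree is {\em tiny} if its root has depth $k\in[1,k^*]$ and size less than $X_k$. A node in no tiny subtree is {\em big} if its size is at least $s'^3$, and {\em small} otherwise. We place the forest on a line of $N=O(n)$ positions. Each aligned interval of $R$ positions carries its own copy of the scheme of Lemma~\ref{lem:module}.

\paragraph{Tiny subtrees.}
Consider the tiny subtrees hanging from a big node of depth $k-1$. Let $m$ be their total size and $X=X_k$. Pack them into at most $2m/X+1$ forests with at most $X$ nodes, called {\em bins}. For every isomorphism type $T$ of bin, fix the following labeling.

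The nodes of size at most $D$ are {\em low}. Pack the trees they form into at most $2X/D+1$ forests with at most $D$ nodes, and sort these by isomorphism type. They then fit into $O(X/R+4^D)=O(X/R)$ consecutive copies of Lemma~\ref{lem:module}. We call the $O(X)$ positions of these copies a {\em slab}; its length depends only on $k$. The other nodes are {\em high}. There are at most $dX/D$ of them, so \cite{FK09} gives them auxiliary labels from a set of size $O(X/d)$.

Apply Lemma~\ref{lem:vectors} with $Q=2$ and one index for each type of bin. A {\em region} is an aligned sequence of slabs indexed by $G$. It receives at most $|G|/4$ bins of a single type $T$, in the slabs $z\in A_T$. A high node of the bin in slab $z$ is labeled by $k$, the region, the point $z+v_T$, and its auxiliary label. As $k\le d$, there are $O(N)$ such labels in all.

Two high nodes are in one bin exactly when their first three fields agree, and then the auxiliary labels decide. Now take a high node with point $z'$ and a low node in slab $z$ of the same region. The decoder looks for a type $T'$ with $z'-z=v_{T'}$. If there is one, it answers according to the fixed labeling of $T'$; otherwise it rejects. By Lemma~\ref{lem:vectors}, such a type exists exactly when the nodes are in one bin, and then $T'=T$.

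At most one region of each type is not full. Including alignment, the tiny subtrees of our node therefore take $O(m)+2^{O(X\log X)}=O(m+\sqrt x)$ positions, where $x\ge X_{k-1}$ is its size.

\paragraph{Small and big nodes.}
A maximal subtree of small nodes, of size $m$, gets $Cm$ positions and is labeled by Lemma~\ref{lem:sets} with $L=O(\log s')$. A big node of size in $[2^i,2^{i+1})$ gets an interval that contains the positions of its descendants and one more, with both ends rounded outward to multiples of $2^{\lfloor0.6i\rfloor}$. Positions are allocated from left to right in depth-first order.

Big nodes of depth between $1$ and $k^*$ have size at least $d^3$. A path from the root therefore contains at most $s'+1$ big nodes of size less than $d^3$, and at most $d+1$ nodes in all. So it contains $O(2^{i/3})$ big nodes of size in $[2^i,2^{i+1})$, and a subtree of size $x$ contains $O(x2^{-2i/3})$ of them. Each wastes $O(2^{0.6i})$ positions. Summing over $i$, the subtree takes $O(x)$ positions. Thus $N=O(n)$, and the number of possible intervals is $\sum_iO(N2^{i-1.2i})=O(n)$.

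Every label determines a set of positions: its interval, its member of $\cS$, its region, or its $R$ positions. A big node is an ancestor of another node exactly when its interval strictly contains that node's set. All pairs not yet discussed are unrelated. The number of labels is $O(n\log d+n(\log s')^{\varphi+\eta})$, which proves the theorem.
\end{proofof}

\section{A small family of sets for trees of bounded size}\label{sec:sets}

This section proves Lemma~\ref{lem:sets}. We lay the tree out on a line, so that nodes become intervals, and then permute the line. Informally, an interval costs $\log N$ bits for one endpoint, $\log L$ bits for its scale, and $\log L$ bits for the significant digits of the other endpoint. The permutation replaces a pair of digits, one from each endpoint, by data worth only $\varphi$ digits. However, a node must then name the scales at which this happens near its endpoints. We pay for these names by leaving the leading digits of very light subtrees untouched.

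We fix a small $\eta$ and obtain the exponent $\varphi+O(\eta)$, which suffices. Asymptotics refer to $L\to\infty$. Put
\[
\lambda=\log\log L,\qquad B=2^{\lfloor(\log L)/\lambda^2\rfloor},\qquad R=\lceil\log L\rceil^6,
\]
and let $K$ be the largest power of $B$ not exceeding $L^{\eta/10}$. Let $c$ be a large absolute constant and $a=c+4$. {\em Level} $j\ge0$ refers to the scale $B^j$. An {\em epoch} is a maximal set of levels with the same value of $\lfloor\log_KB^j\rfloor$. We write $[x]_K$ for $x$ rounded down to an integer power of $K$.

\subsection{Distributing items with prescribed residues}

\begin{lemma}\label{lem:coins}
Consider an ordered full binary tree whose leaves are called {\em pools}, and one extra pool. Let the pools have prescribed residues modulo $B$ with sum zero. One can give every internal node, and the extra pool, a {\em store} of $O(B\log B)$ consecutive items, their number divisible by $B$, and distribute all items to the pools with the prescribed residues, so that the following hold.
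\begin{enumerate}
\item The store of a node $\nu$ has recipients in both subtrees of $\nu$. Each recipient is at most $20$ generations below $\nu$, or is reached from such a node by a left step followed by right steps. The extra store serves the extra pool and leaves in this position relative to the root.
\item The {\em holding} of a node, that is, what its leaves receive from stores outside its subtree, consists of $O(\log B)$ intervals from $O(1)$ stores. Given these stores, it is specified by $\varphi\log B$ bits. The content of the extra pool is specified by $\log B$ bits.
\end{enumerate}
A recipient's share is allowed to be empty.
\end{lemma}

\begin{proof}
Let $\delta=0.001$ and let $D$ be the largest multiple of $2^{20}$ with $2D\le(1-\delta)\log B$. A store consists of $D$ intervals, called coins, and a filler of length in $[B,2B)$ that makes the total divisible by $B$. The length of a coin lies in $[0,B)$. It depends only on the index of the coin and on the depth of its store modulo $20$.

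A node holds $D/2^i$ coins of its $i$th ancestor for $1\le i\le20$, a part of its parent's filler, and at most one {\em packet}. An internal node sends this packet to its right child. It sends its oldest coins and the filler part to its left child, as a new packet. It halves each of the other $20$ sets of coins, its own $D$ coins included, between its children. Finally it gives the first $y$ items of its own filler to the left child and the rest to the right child, where $y$ is taken from a fixed set $Y$.

Let $H$ be the binary entropy function. Since $\sum_{i\ge1}H(2^{-i})<3.16$, there are $O(B^{1.58})$ states, where a state consists of the depth modulo $20$ and the coins held outside the packet. In each state, the number of halvings is $\prod_{i=0}^{19}\binom{D/2^i}{D/2^{i+1}}$, which lies between $B^{1-2\delta}$ and $B^{1-\delta}$.

Choose the coin lengths independently and uniformly. Any $k+1$ halvings whose incidence vectors are affinely independent over $\mathbb F_2$ have equal sums modulo $B$ with probability $B^{-k}$. For $k=3/\delta$, a union bound gives lengths for which this happens in no state. Each residue is then attained by at most $2^k$ halvings, so each state attains $\Omega(B^{1-2\delta})$ residues. By another union bound, a random set $Y$ of $\lceil B^{3\delta}\rceil$ shifts completes these to all residues in all states.

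We can therefore always give the left child the sum of the residues of its leaves, and the right child is then correct too. A holding takes at most $(1.58+H(2^{-20})+6\delta)\log B+O(1)<\varphi\log B$ bits. To start, let the extra store consist of the stores of $20$ imaginary ancestors. Put the imaginary parent in a fixed state, treat the root as its left child, and give everything else to the extra pool. This step depends only on one residue.
\end{proof}

\subsection{The layout}

Replace the given tree by a full binary tree with one leaf for each original node, such that every original subtree is the leaf set of a node. From now on, sizes count leaves. Leaves will be mapped to singletons.

We define certain subtrees, called {\em units}. A unit $U$ has a size $x_U$ and a number $\mu_U$. The whole tree is a unit with $\mu=0$. Given $U$, follow its heavy path downward, always entering a larger child, and list the subtrees hanging from it, ending with the final leaf. The {\em batch} of $U$ is the shortest initial part of this list of total size at least $\max\{2\mu_U,x_U/L^3\}$, or the whole list if there is none. The remaining subtree, if any, is the {\em successor}. The members of the batch and the successor are the {\em parts} of $U$. Parts other than leaves are units with parent $U$. If the successor has size at least $x_U/2$, its number $\mu$ is the size of the batch. All other parts have $\mu=0$. An internal node {\em belongs} to the unit whose batch contains its light child.

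Along nested units, the size halves every $O(\log L)$ steps. Hence
\begin{equation}\label{eq:nest}
\mbox{a leaf lies in $O(\log^2L)$ units with sizes in any range $[x,xL^{O(1)}]$.}
\end{equation}
For a unit $U$ with parent $V$, define
\[
t_U=\max\Big\{1,\frac{\log(x_V/x_U)}{3\log L}\Big\},\quad
\ell_U=[x_U/K]_K,\quad z_U=[x_U/(Kt_U^\varphi)]_K,\quad y_U=\min_{U'\supseteq U}z_{U'},
\]
with $t=1$ for the whole tree. The values $t_U$ of the units containing a leaf sum to $O(L\log L)$.

Each unit is laid out in one of the two directions of the line, in this order: a gap, its successor, its batch from bottom to top, and another gap. The successor gets the opposite direction, and the other parts get any direction. Each gap has $\lceil g_U\rceil+3$ empty positions, with $g_U$ defined below, and has a {\em mark} in its middle third. The first mark is the {\em anchor}. A node $v$ belonging to $U$ gets the interval $I_v$ from the anchor of $U$ to the far end of the layout of its light child. This end is the {\em tip} of $v$. Ancestry is strict containment of these intervals. {\em Leaf distance} means distance with all gaps deleted.

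The {\em sites} of a unit $V$ are its two ends, with size $x_V$ and {\em reach} $\ell_V$, and the two ends of each unit $U$ that is a part of $V$, with size $x_U$ and reach $z_U$. A {\em chain} of $V$ consists of $k\le\lceil30/\eta\rceil$ sites $p_i$, with sizes $x_i$ and reaches $z_i$, and levels $j_1>\dots>j_k$. We require that $x_i/L^2\le B^{j_i}<z_i$ and that $p_{i+1}$ is within leaf distance $2B^{j_i+a}$ of $p_i$. With $j_0=\infty$, the weight of the chain is
\[
\omega=\prod_{i=1}^k\min\{x_i,B^{j_{i-1}}\}/B^{j_i}.
\]
Let $h_V$ count the levels $j$ with $y_V\le B^j<\ell_V$ for which an end of $V$ is within leaf distance $B^{j+a}$ of an end of a unit $P$ such that
\begin{equation}\label{eq:h}
\mbox{the parent of $P$ contains $V$,}\qquad y_P>B^j,\qquad x_Pt_P<L^{1+\eta}B^{j+a+2}.
\end{equation}
Put $\Phi_V=(x_V/y_V)^\theta B^{h_V}$. Let $\hat g_U$ be the maximum of $x_Ut_U/L^{1+\eta}$ and of the values $B^{j_k+a+2}$ over all chains, of any unit $V$, whose last site is an end of $U$ and which have $\omega\Phi_V\ge L^{1+2\eta}$. Note that $\hat g_U\le x_U$. Set $g_U=\max_{U'\subseteq U}\hat g_{U'}$, except that $g=x$ for the whole tree.

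\begin{claim}\label{cl:length}
The layout of every unit $W$ has length $O(x_W)$.
\end{claim}

\begin{proof}
We first show that $\sum_{V\subseteq W}x_V\Phi_V\le x_WK^4L^{1+\eta+o(1)}$. Given $V$, choose $U\supseteq V$ with $z_U=y_V$. Then $x_V\le x_U\le K^2t_U^\varphi y_V\le L^2y_V$. If $h_V=0$, then $\Phi_V\le K^2t_U$. By (\ref{eq:nest}), such units contribute $K^2L^{1+o(1)}$ per leaf.

Otherwise let $j$ be the highest level counted by $h_V$, with witness $P$. The parent of $P$ strictly contains $U$, since its value $y$ exceeds $z_U$. Also $x_P\le L^2x_U$. Hence $t_P\ge t_U/3$, and
\[
x_V\Phi_V\le B^{j+1}(x_V/y_V)^\varphi=O(B^{j+1}K^4t_P^{\varphi+1})=O(K^4x_Pt_P),
\]
where we used $B^j<z_P$. By (\ref{eq:h}), $x_Pt_P\le L^{1+\eta}x_V$. With (\ref{eq:nest}), this handles the units with $x_V\ge x_W/L^2$. For the others, $P$ lies within $2x_W$ leaves of $W$, and the values $x_Pt_P$ of such units sum to $O(x_WL\log L)$. Each $P$ is a witness at $O(\lambda^2)$ levels, and at each level for $O(\log^2L)$ units. This proves the estimate.

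For a chain, $B^{j_k}\omega=x_1\prod_{i\ge2}\min\{x_i/B^{j_{i-1}},1\}$. Summing over $p_1$ gives $O(x_V)$, summing over each further site gives a factor $O(B^a)$, and each level has $O(\lambda^2)$ choices. So the sum over all chains of $V$ is $x_VL^{o(1)}$. A chain used in the definition of $\hat g$ has $B^{j_k}\le B^{j_k}\omega\Phi_V/L^{1+2\eta}$. Therefore $\sum_{U\subsetneq W}\hat g_U\le x_WL^{-\eta/2}$. Finally, $g_U=\hat g_{U'}$ implies $x_{U'}\ge x_U/L^2$, so passing from $\hat g$ to $g$ costs a factor $O(\log^2L)$. Rounding adds $O(1)$ per unit.
\end{proof}

At level $j$, a unit is {\em large} if $B^j<\ell_U$, {\em active} if $B^j<y_U$, and {\em wide} if $g_U\ge B^{j+a+2}$. Each property passes to the parent. A unit is {\em live} if it is active and not wide. A large unit that is not wide has size in $[KB^j,L^2B^j]$, and its large parts have $t=1$. We choose each anchor to be a multiple of $B^j$, where $j$ is the lowest level at which its unit is not wide.

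Let $v$ belong to $V$. A site of $V$ is {\em hit} at level $j$ if its reach exceeds $B^j$, the unit of which it is an end is not wide, and it is within leaf distance $B^{j+a}$ of the tip of $v$. A level at which some site is hit is an {\em event} for $v$.

\begin{claim}\label{cl:events}
Suppose that $v$ has $e>0$ events. They form $O(1/\eta)$ intervals. Given $\lceil\log_Bx_V\rceil$, they can be specified by $b$ bits, where
\[
b+\theta e\log B+\theta\log\Phi_V\le\theta(1+2\eta)\log L+o(\log L).
\]
\end{claim}

\begin{proof}
Start with $j_0=\infty$. Among the sites hit below $j_{i-1}$, consider those of greatest reach. Let $p_i$ be one that is hit at the lowest level, and let $j_i$ be this level. The reaches strictly decrease, and the events are the levels in the intervals $[j_i,\min\{\log_Bz_i,j_{i-1}\})$.

The first $k\le\lceil30/\eta\rceil$ terms form a chain. Its last unit is not wide at $j_k$, so $\omega\Phi_V<L^{1+2\eta}$. On the other hand, $\log_B\omega$ is at least the length of the union of the intervals $[j_i,\log_B(Kz_i)]$, so $\omega\ge K^k$. Hence the sequence stops before $\lceil30/\eta\rceil$ terms.

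The length of each interval of events takes $O(\lambda)$ bits. Let $d_i$ be the number of levels between the $i$th interval and the previous one, or $\lceil\log_Bx_V\rceil$ if $i=1$. It takes $\log(1+d_i)+O(\lambda)$ bits. If $d_i>0$, then
\[
\log(1+d_i)\le\theta\log\big(\min\{x_i,B^{j_{i-1}}\}/z_i\big)+O(\lambda).
\]
This is clear if the minimum is $B^{j_{i-1}}$. Otherwise use $d_i=O(t\log L)$ and $x_i/z_i\ge t^\varphi$, where $t=t_U$ for an end of a part $U$, and $t=1$ for an end of $V$. Summing gives $b+\theta e\log B\le\theta\log\omega+o(\log L)$.
\end{proof}

\subsection{The permutation}

Round $N$ up to a power of $B$ and put the layout in the given interval $I$. A {\em block} of level $j$ is an aligned interval of $B^j$ addresses. Its address is its first element, and its {\em digit} is its index within its block of level $j+1$. From the top level down, we construct an ordering $\Pi_j$ of the blocks of level $j$, in which the block in place $p$ occupies the positions $[pB^j,(p+1)B^j)$. The set $S_v$ consists of the addresses occupying $I_v$ in $\Pi_0$. Any permutation preserves containment, so it only remains to count the possible sets $S_v$.

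To obtain $\Pi_j$, replace each block of $\Pi_{j+1}$ by its sub-blocks, in order. Then remove the sub-blocks of some blocks, which serve as stores, and reinsert them at pools, in order of address within each pool. A pool {\em beside} a mark is inserted at distance between $B^{j+c+1}$ and $2B^{j+c+1}$ from it, just before a block whose address is an odd multiple of $B^{j+c}$. Let $F(p)$ be the number of blocks inserted to the left of position $p$, modulo $B$. A mark $p$ is {\em aligned} if we prescribe $F(p)\equiv\lfloor p/B^j\rfloor$. The block at $p$ then has digit $0$. There are two kinds of operations.

\paragraph{Group operations.}
The marks of live and wide units cut the line into {\em runs}. The owner of a run is the smallest such unit whose marks enclose it. The lower end of the run is the end toward the owner's anchor. A run is {\em long} if its length is at least $B^{j+c+3}$. The other runs join the live marks into {\em clusters}. By (\ref{eq:nest}), an interval of length $O(B^{j+a+1})$ contains $O(\log^2L)$ live marks, so clusters are shorter than $B^{j+a}$.

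In each cluster, align a mark that has the most live marks within distance $2B^j$, and let $F$ be constant on the cluster. Prescribe $F=0$ at wide marks. At the middle of a long run, prescribe the value of $F$ at its owner's anchor. Put a pool in each long run beside each end that is a live mark other than the owner's anchor. The prescribed values determine the residues of the pools.

The {\em base} of a long run is the interval from its owner's anchor to its middle. Bases are nested or disjoint, and the residues in a base sum to zero. Group the pools by the smallest base containing them. A nonempty group consists of the lower pool of the run defining the base and of some upper pools, and its residues sum to zero. Arrange the upper pools in an ordered binary tree: within each owner, starting from the anchor, join its pools and the trees of its live parts one at a time. Apply Lemma~\ref{lem:coins}, with the lower pool as the extra pool.

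Say that $v$ {\em splits} an operation if the operation has pools both inside and outside $I_v$. If $v$ belongs to a live or wide unit, then $I_v$ is nested with or disjoint from every base. So $v$ splits at most one group, and the pools of that group inside $I_v$ are the leaves below one node.

\paragraph{Straightening operations.}
A unit $U$ is {\em straightened} if it is large, is neither active nor wide, and has $B^j<[\mu_U/K]_K$. Put one pool beside its anchor, on the outer side. Next consider the stretches between the marks of $U$ that remain when its large parts are removed, from mark to mark. Among those of length at least $B^{j+a}$, take the farthest from the anchor, and put a second pool in it beside its far end. If there is none, put the second pool beside the anchor, on the inner side. Divide a store of one block between the two pools so as to align the anchor. Treat outer units first.

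A straightened unit has $t_U=1$, so its parent is not active. Its anchor lies at distance at least $K^{e+2}$ from both marks of its parent, where $e=\lfloor\log_KB^j\rfloor$. It is therefore at least this far from all live marks, and from all other anchors straightened in the same epoch. The two pools enclose no wide mark and no previously aligned mark.

\paragraph{The stores.}
The {\em hull} of a store is the interval spanned by its recipient pools. It contains no wide mark. By Lemma~\ref{lem:coins}(1), its length $\Delta$ lies between $B^{j+c+1}$ and $L^3B^j$.

A point lies in $O(\log^4L)$ hulls. Indeed, by (\ref{eq:nest}) it is spanned by $O(\log^2L)$ operations. In the tree of a group, consider the path from the root to the node separating the pools on the two sides of the point. It changes direction $O(\log^2L)$ times, again by (\ref{eq:nest}). If the path leaves a node by $22$ steps in one direction, the hull of that node misses the point.

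The {\em depot} of a store is the block of $\Pi_{j+1}$ in its hull whose address is divisible by the highest power of two, with ties broken by address. The stores of a depot are taken from the sibling blocks that follow it, in order of decreasing hull length. They use at most $R$ blocks.

The following facts hold by induction from the top level. They also show that the pools and stores can be placed as described.
\begin{enumerate}
\item[(F1)] A sub-block that is not removed stays within $2RB^{j+1}$ of the position of its parent. A block with digit $0$ is never a store. Hence its first sub-block, the first sub-block of that, and so on, are never removed.
\item[(F2)] Distinct blocks of $\Pi_{j+1}$ with addresses divisible by $B^{j+c}$ are at least $B^{j+c-1}/2$ apart.
\item[(F3)] Any $O(B^4)$ consecutive blocks of $\Pi_j$ form $O(\log B)$ intervals of addresses.
\item[(F4)] If $B^{i+2}\le\Delta<B^{i+3}$, the address of the depot is divisible by a power of two that is at least $\Delta/R\ge B^{i+1}\ge B^{j+c}$.
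\end{enumerate}
For (F4), apply (F3) at level $i$ to the middle third of the hull, and follow the first sub-blocks down by (F1). The same argument at level $j+c-1$ finds a place for each pool. Fact (F1) follows from the bound on hulls and from (F4). For (F2), the two blocks start distinct blocks of level $j+c-1$. The $B$ sub-blocks of the left one stay between them, and later shifts are $O(RB^{j+c-2})$. For (F3), the stretch meets at most one depot and one insertion point, by (F2). At most three pools share that point: one in a run, one beside a straightened anchor, and one in a stretch. The other blocks descend from $O(B^3)$ consecutive blocks of $\Pi_{j+1}$, and five such steps reduce their number to $O(1)$. Finally, no operation reaches outside the layout, so $S_v\subseteq I$.

\subsection{Counting the sets}

Fix a node $v$ belonging to $V$, and let $J$ be the least level such that $B^J$ is at least the length of the layout of $V$. We give a self-delimiting description of $S_v$. It begins with $J$, which takes $\log L+O(1)$ bits. It continues with $\lceil\log_Bx_V\rceil$ and the levels at which $V$ is large or wide, which take $O(\lambda)$ bits, and with the events.

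The {\em view} of a point at level $j$ is the part of $\Pi_j$ within distance $B^{j+4}$ of it. Going down the levels, the reader of the description computes the views of both endpoints of $I_v$, and the set $A_j$ of blocks of $\Pi_j$ that start in $I_v$. Thus $A_0=S_v$. Once $V$ is large and wide, the anchor is dropped: it is then a block boundary far from all hulls. A point is {\em round} if a block with digit $0$ lies within $R^2$ places of it. It is {\em close} to a pool if their distance is at most $2B^{j+4}$. The step from $j+1$ to $j$ uses the following data.
\begin{enumerate}
\item[(a)] For each endpoint not close to a pool, its block and the number of store blocks removed from its view. By (F1) and (F2), this takes $\log B+O(\lambda)$ bits, and only $O(\lambda)$ bits if the endpoint is round.
\item[(b)] For each endpoint close to a pool, its position and the contents of the nearby pools. This takes $O(\log B)$ bits, with a constant independent of $c$.
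\item[(c)] For each operation split by $v$, what the pools inside $I_v$ receive from stores shared with pools outside. This takes $\varphi\log B+O(\lambda)$ bits for a holding, and $\log B+O(\lambda)$ bits for a lower pool or a straightening.
\item[(d)] A further $O(\lambda)$ bits identifying the stores in $A_{j+1}$ whose hulls contain $I_v$.
\end{enumerate}
In (b) and (c), each store can be located with $O(\lambda)$ bits. Its hull contains an endpoint or ends close to one. We give $\lfloor\log(\Delta/B^j)\rfloor$. By (F3) and (F4), the depot is then one of $O(R)$ candidates in the view of that endpoint at level $i$. We give this candidate and the offset of the store. In (d), the depot is in a view, or is the most divisible block of $A_{j+1}$. The stores in question precede those whose hulls lie inside $I_v$, so one threshold suffices. Every store not covered by (b)--(d) lies, with all its pools, either inside or outside $I_v$. Hence the data determine $A_j$ and the new views.

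\paragraph{The levels below $J$.}
There are $O(\log_BK)$ such levels at which $V$ is not large. At these, $V$ contains no large unit, so $I_v$ contains $O(1)$ pools. They cost $O(\log K)$ bits in all.

Call a level at which $V$ is large {\em irregular} if a retained endpoint $z$ is close to a pool, or if $z$ is within $B^{j+a}$ of a live mark or a straightened anchor without being within $5B^j$ of an aligned mark.

\begin{claim}\label{cl:irregular}
Each epoch has $O(\lambda)$ irregular levels.
\end{claim}

\begin{proof}
Only one straightened anchor can matter for $z$ in an epoch, and it accounts for at most $a$ levels. A pool in a stretch can be close to $z$ only if it belongs to the straightening of $V$. The stretches of $V$ are fixed in the epoch, so this accounts for $O(1)$ levels.

For live marks, let $n_j$ be the number of them within $B^j$ of $z$. It is nondecreasing in the epoch and is $O(\log^2L)$. If live marks make $j$ irregular and $j+a+1$ is in the epoch, then $n_{j+a+1}\ge\max\{1,2n_j\}$. Indeed, if $n_j>0$, the aligned mark of the cluster at $z$ is farther than $5B^j$ from $z$, and has at least $n_j$ live marks within $2B^j$.
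\end{proof}

We now bound the cost of a level at which $V$ is large. Except in the first case, assume that the level is not irregular.
\begin{enumerate}
\item {\em $V$ is wide and there is no event.} No hull comes within $B^{j+5}$ of the tip or contains $I_v$. One digit of the tip suffices, which is exactly $\log B$ bits.
\item {\em $V$ is live and there is no event.} The anchor is round. The interval $I_v$ contains the same group pools as a base, and splits no operation. The cost is $\log B+O(\lambda)$.
\item {\em $V$ is live or wide and there is an event.} The anchor is round or dropped. At most one operation is split, a group or the straightening of the successor, and in that case the tip is round. The cost is at most $\varphi\log B+O(\lambda)$.
\item {\em $V$ is neither active nor wide and there is an event.} Charge the straightening of $V$, if any, to the anchor. For any other split operation, an endpoint lies between a pool and the mark beside which it was placed, and this mark is live or is a straightened anchor. Charge the operation to that endpoint. A charged endpoint is round. It is charged only once, because $V$ lies in one run and straightened anchors are isolated. The cost is thus at most $2\log B+O(\lambda)$, plus $\theta\log B$ if $I_v$ contains the upper pool of this run. In the latter case the level is counted by $h_V$.
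\item {\em $V$ is neither active nor wide and there is no event.} The tip is within leaf distance $\max\{2\mu_V,x_V/L^3\}$ of the far end of $V$, so $2\mu_V>B^{j+a}$. Hence $V$ is straightened, except at $O(\log_BK)$ levels, which cost $O(\log K)$ bits in all. If $V$ is straightened, the anchor is round and the second pool lies beyond the tip. No operation is split, and the cost is $\log B+O(\lambda)$.
\end{enumerate}
By Claim~\ref{cl:events}, there are $O(\lambda^2)$ levels outside the first case, in $O(1/\eta)$ epochs. An irregular level costs $O(\log B)$ bits, since at most two operations are split. So the irregular levels and the terms $O(\lambda)$ contribute $o(\log L)$ bits. The fourth case occurs at most $\log_B(x_V/y_V)$ times. If there are $e>0$ events, the remaining excess over $\log B$ bits per level is at most
\[
\theta e\log B+(1-\theta)\log(x_V/y_V)+\theta h_V\log B=\theta e\log B+\theta\log\Phi_V.
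\]
If $e=0$, it is zero. By Claim~\ref{cl:events}, the events and the levels below $J$ take $J\log B+(\theta+O(\eta))\log L$ bits.

\paragraph{The levels from $J$ upward.}
Here we keep only the view of the tip. The view of the anchor at level $J$, and $A_J$, cost $O(\log B)$ more bits. Call a level {\em quiet} if the tip is neither round nor close to a pool. Let $J^*$ be the first level that directly follows $4\lceil\log_BL\rceil$ consecutive quiet levels above $J$, or the top level if there is none. One flag per level specifies $J^*$.

Suppose that these quiet levels start at $i_0$. The views below $i_0$, and the depots they refer to, only involve blocks within distance $O(L^3B^{i_0})$ of the tip. At level $J^*-1$ these lie within $O(R)$ places of the tip, by (F1). As the tip is not round, they lie in one block of level $J^*$. We name this block with $\log(N/B^{J^*})$ bits and descend from it, leaving unknown entries of the views blank.

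A quiet level costs $\log B+O(\lambda)$ bits. A round level with no close pool costs $O(\lambda)$ bits. If the tip is close to a pool at level $j$, then by (F2) it is close to none at levels $j+1,\dots,j+c-6$. By (F1) it is round at levels $j+4,\dots,j+c-6$. For $c$ large, the levels that are not quiet therefore cost at most $\frac12\log B$ bits on average. This saving pays for the overhead $O(\lambda^3)$ of every maximal sequence of quiet levels but the last. So these levels take $\log(N/B^J)+o(\log L)$ bits.

The whole description has at most $\log N+(1+\theta+O(\eta))\log L$ bits. This completes the proof of Lemma~\ref{lem:sets}. \qed

\section{A matching lower bound for $\cF(n,d)$}

The lower bound has two steps. We first construct a random tree with at most $s/2$ nodes that a small set of labels is extremely unlikely to accommodate. We then spend about $\log^*n$ levels of depth to transfer this property to forests with $n$ nodes.

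\begin{theorem}\label{thm:lower}
For every fixed $\eta>0$, we have $\Lambda(n,d)=\Omega\big(n(\log d+(\log s)^{\varphi-\eta})\big)$.
\end{theorem}

Fix a decoder. A set of labels {\em hosts} a forest if the forest has a correct labeling from that set. Fix $k\ge2$, let $h$ be a large power of two, and put $\ell=\log h$. Constants may depend on $k$. Define
\[
t_0=P_0=h,\qquad t_{i+1}=t_iP_i,\qquad P_{i+1}=t_{i+1}P_i .
\]
Thus $t_k=h^{F_{2k+1}}$ and $P_k=h^{F_{2k+2}}$, where $F_1=F_2=1,F_3=2,\dots$ are the Fibonacci numbers. Let $Y=P_k^{10}$, $N=Y^7$ and $p=2^{-Y^5}$.

\begin{lemma}\label{lem:hard}
There are a number $x\le2^{ht_k}$ and a random tree with at most $x$ nodes such that every set of at most $xP_k/h^5$ labels hosts the tree with probability less than $p$.
\end{lemma}

\subsection{The random tree}

We define random trees $\cT(i,\sigma)$ of {\em tier} $0\le i\le k$ and height parameter $\sigma\ge0$. Each has a {\em spine}, which is a path starting at the root. Put $w_\sigma=N^\sigma$. The tree $\cT(k,\sigma)$ is a spine of $w_\sigma$ nodes with a copy of $\cT(0,\sigma)$ hanging from its last node. For $i<k$, the tree $\cT(i,0)$ is one spine node with one child.

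For $i<k$ and $\sigma>0$, the tree consists of $N$ trees of parameter $\sigma-1$, called {\em atoms} and numbered from bottom to top. Each has a new node, its {\em head}, above its root. Divide the indices into $m=N/t_{i+1}$ {\em zones} of $t_{i+1}$ consecutive indices. Independently in each zone, choose $a$ uniformly in the second quarter of the zone, and $b-a$ uniformly in $(P_i/2,P_i]$. These choices are the {\em shape}. Atoms $a$, $a+1$ and $b$ are {\em special} and have tier $i+1$. Atoms $a+2,\dots,b-1$ have tier $0$, and the others have tier $i$. Given the shape, the atoms are independent.

The heads and spines of atoms $a+1,\dots,b-1$ are concatenated into a side branch, which hangs from the last spine node of atom $b$. The heads and spines of all other atoms, the {\em main} atoms, are concatenated into the spine.

By induction, the spine has at least $w_\sigma/(P_i\cdots P_{k-1})\ge w_\sigma/t_k$ nodes, and these need distinct labels. At most $3N/t_k$ atoms have tier $k$, so the tree has $O(w_\sigma(1+\sigma/t_k))$ nodes.

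Put $\varepsilon=1/(t_k\ell^{10k})$ and $r_\sigma=(1+\varepsilon)^\sigma/2$. Let $e_0=d_0=0$ and $G_k=1$, and define
\[
e_i=10^{k-i+1}\varepsilon t_i,\quad d_i=\ell^{9i}\varepsilon t_i\quad(i\ge1),\qquad G_i=t_iG_{i+1}/\ell^{20}\quad(i<k).
\]
A pair $(W,Q)$ hosts a tree if it has a correct labeling with spine labels in $Q$ and all other labels in $W$. We work in a universe of at most $2^Y$ labels, and write $\ln^+=\max\{0,\ln\}$.

\begin{claim}\label{cl:main}
If $r_\sigma\le P_k/h^4$ and $(W,Q)$ hosts $\cT(i,\sigma)$ with probability at least $p$, then
\[
|W|\ge r_\sigma w_\sigma\big(1-e_i+d_i\ln^+(G_iw_\sigma/|Q|)\big).
\]
\end{claim}

The claim implies Lemma~\ref{lem:hard}. The largest admissible $\sigma$ is $O(t_k\ell^{10k+1})$. Take $\cT(0,\sigma)$, $x=w_\sigma\ell^{10k+2}$ and $Q=W$, with $W$ as the universe.

\medskip
\begin{proofof}{Claim~\ref{cl:main}}
We use induction on $\sigma$. Tier $k$ follows from tier $0$, since $|Q|\ge w_\sigma$. The case $\sigma=0$ holds because $|W|\ge1$ and $d_i\ell=o(1)$. Suppose that the claim fails for some $i<k$ and $\sigma>0$. Write $w=w_{\sigma-1}$, $r=r_{\sigma-1}$ and $\tau=w/Y$. The {\em main case} is that $i\ge1$ and $|Q|<G_iw_\sigma$. Regard $W$ and $Q$ as disjoint sets. Let $\Omega=W\cup Q$ in the main case, and $\Omega=W$ otherwise. Then $|\Omega|\le Yw_\sigma$.

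\paragraph{Frames.}
Given a shape and a correct labeling, we build sets $Q_j$ and $T_j$ that contain the spine labels and the other labels of atom $j$. Their union is the {\em territory} of $j$. Start with all labels, in $W$ or $Q$ as appropriate, that the decoder places below exactly the same heads as the nodes of atom $j$. Different territories are disjoint.

Whether a node is an ancestor of a node in another atom depends only on the two atoms and on whether the first node is on its atom's spine. So it makes sense to say that a member of $Q_j$ or $T_j$ {\em errs} on an element of $\Omega$ in another territory. While some label actually used errs on more than $\tau$ elements, record it and delete these elements from their territories. Then delete from each $Q_j$ and $T_j$ all labels that still err on more than $\tau$ elements. No atom loses a label that it uses. We call the result a {\em frame}. It is determined by the labels of the heads and at most $NY^2$ records, so a shape has at most $2^{3NY^3}$ frames.

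An atom is {\em good} if $(T_j,Q_j)$ hosts a random tree of its tier with probability at least $p$. A frame is good if at most $N/Y$ atoms are not good. Any other frame hosts all atoms with probability at most $p^{N/Y}=2^{-NY^4}$. Hence a random shape has a good frame with probability at least $p/2$. Fix a good frame for each such shape, and write $q_j=|Q_j|/w$. The induction hypothesis applies to its good atoms. Put $\kappa=\ell^{9i+1}\varepsilon t_{i+1}=d_{i+1}/\ell^8$, and note that $\kappa\le t_{i+1}/t_k$.

\paragraph{The two simple cases.}
Suppose that $i\ge1$ and $|Q|\ge G_iw_\sigma$. Each zone has at least $P_i/3$ atoms of tier $0$ and three special atoms, so
\[
|W|/(rw)\ge N(1-e_i)+m(P_ie_i/3-3e_{i+1})-N/Y\ge N(1-e_i+\varepsilon).
\]
This is the desired bound.

Suppose that $i=0$. Compare $|W|<(1+\varepsilon)Nrw$ with the sum of the bounds on $|T_j|$. We find that all but $o(m)$ special atoms have $q_j\ge G_1/2$, and that $|W\setminus\bigcup T_j|=O(\kappa mrw)$. In a zone whose atoms are good, $Q_{a+1}$ is disjoint from $T_{a+1}$, since they give opposite answers on the rest of the side branch. So $Q_{a+1}\subseteq W\setminus\bigcup T_j$, and $G_1=O(\kappa r)=O(P_{k-1}/h^2)$. But $G_1\ge P_{k-1}/(h\ell^{20k})$, a contradiction.

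\paragraph{The main case: little is wasted.}
Let $q=|Q|/w_\sigma\in[1/t_k,G_i)$ and $\gamma=1-e_i+d_i\ln(G_i/q)+d_i=1+O(d_i\ell)$. Define a measure $\nu$ on $\Omega$ with weight $1/(rw)$ on each element of $W$ and $d_i/(qw)$ on each element of $Q$. Then $\nu(\Omega)\le(\gamma+2\varepsilon)N$, and any $\tau$ elements have measure at most $1$.

Let $Z_j=T_j\cup Q_j$ for main atoms and $Z_j=T_j$ for the others. Put $\chi(u)=u-1-\ln u\ge0$. For a good atom, the induction hypothesis gives
\[
\nu(Z_j)\ge\begin{cases}
\gamma+d_i\chi(q_j/q)&\mbox{in tier }i,\\
\gamma-O(\kappa/P_i)&\mbox{in tier }0,\\
\gamma-O(\kappa)+d_{i+1}\ln^+(G_{i+1}/q_j)&\mbox{in tier }i+1.
\end{cases}
\]
Summing over the atoms, we obtain
\begin{equation}\label{eq:waste}
\nu\Big(\Omega\setminus\bigcup Z_j\Big)+\sum_j|\nu(Z_j)-\gamma|+d_i\sum\chi(q_j/q)+d_{i+1}\sum\ln^+(G_{i+1}/q_j)=O(\kappa m),
\end{equation}
where the last two sums are over the good atoms of tiers $i$ and $i+1$, respectively. So all but $O(m/\ell^8)$ special atoms have $q_j\ge G_{i+1}/2$. Call an atom {\em normal} if it is good, has tier $i$, and has $q/2\le q_j\le2q$. We have $\kappa m/\nu(Q)=\ell/t_i$. By (\ref{eq:waste}), all but a fraction $O(\ell/h)$ of the atoms are normal, and their sets $Q_j$ cover all but a fraction $O(\ell/h)$ of $Q$.

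\paragraph{A partition that does not depend on the frame.}
Divide the zones into $g=\lfloor m/\ell^2\rfloor$ {\em groups} of $\ell^2$ consecutive zones, ignoring any remainder. Starting with the single {\em box} $\Omega$, draw $M=\lfloor g/\ell\rfloor$ independent uniform pivots from $Q$. Each pivot splits the box containing it into its descendants, according to the decoder, and the rest.

Fix a good frame. We maintain {\em intact} boxes, each associated with an interval of atoms. An element of an intact box is {\em in place} if it is in the territory of an atom of that interval. Initially $\Omega$ is intact. A pivot that is in place and belongs to a normal atom $j$ produces two intact boxes, associated with the atoms before and after $j$. Apart from the territory of $j$, it misplaces at most $\tau$ elements. Any other pivot produces boxes that are not intact. At each step, the probability of destroying an intact box in this way is $O(\ell/h+M/N+M\tau/|Q|)=O(\ell/h)$.

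A group is {\em sound} if it lies in the interval of an intact box and its normal atoms have at least $|Q|/(4g)$ elements of $Q$ in place. While an interval of groups lies in one intact box and contains $u$ sound groups, each pivot splits it with probability at least $u/(4g)$. Since $\log g=O(\ell)$, a union bound shows that with probability $1-o(1)$, for every $l$, each intact box has $O(\ell g/l)$ sound groups after $l$ pivots. The expected number of sound groups lost with destroyed boxes is therefore $O(\ell^3g/h)+o(g)=o(g)$. Another $o(g)$ groups are unsound because they have too few normal atoms, contain a pivot, or have too many misplaced elements. So, with probability at least $1/2$, in the end all but $o(g)$ groups are sound and each box has $O(\ell^2)$ sound groups.

By averaging, we can fix the pivots so that this holds for a set of shapes of probability at least $p/4$. For such a shape, if a nonnegative quantity has sum $O(Xm)$ over the boxes, then all but $o(g)$ groups lie in boxes where it is at most $\ell^5X$.

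\paragraph{Comparison with a reference frame.}
Fix one good frame $(T_j^0,Q_j^0)$, of any shape, as a reference. Call the labels in $Q\setminus\bigcup Q_j^0$ and in $W\setminus\bigcup T_j^0$ {\em spare}. Put $E=G_{i+1}w/4$, and trim each $Z_j^0$ to measure at most $2$. Apply the last remark together with (\ref{eq:waste}) for both frames. For each of our shapes, at least half of the groups lie in an intact box $\beta$ with the following properties.
\begin{enumerate}
\item The box differs by measure $O(\ell^5)$ from the union of the sets $Z_j$ of its interval, and $\sum|\nu(Z_j)-\gamma|=O(\ell^5)$ over this interval. All but measure $O(\ell^5)$ of the box lies in the trimmed sets $Z_j^0$.
\item The box has at most $\ell^6P_iG_iw=4Et_{i+1}/\ell^{14}$ spare labels of $Q$, and at most $\ell^5\kappa rw\le Et_{i+1}P_i/h^3$ spare labels of $W$.
\item Each special atom $j$ of the group has at least $E$ labels of $Q_j$ in the box.
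\end{enumerate}
Order $\beta$ by the atoms of the reference frame, putting the remaining elements last, and use cumulative measure as a coordinate. Let $D(u)$ be the set of descendants of the label $u$ in $\beta$, and let $j_1$ be the first atom of the interval of $\beta$. Consider a zone of the group. By the first property, each $u\in Q_a$ has $\nu(D(u))=\gamma(a-j_1)+O(\ell^5)$, and likewise for $b$.

Suppose that $Q_a$ and $Q_b$ contain labels $u_a$ and $u_b$ that are not spare. Then $D(u_a)$ and $D(u_b)$ are initial segments of $\beta$, up to measure $O(\ell^5)$. For each $u\in Q_{a+1}$, the set $D(u)$ agrees with $D(u_b)\setminus D(u_a)$ up to the same error. It has measure $\Omega(P_i)$, whereas labels in the sets $T_j^0$ have $\nu(D(u))=O(\ell^5)$. So $u$ is spare. Consequently every zone of the group satisfies one of the following conditions, with tolerance $\ell^6$:
\begin{itemize}
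\item at least $E$ spare labels $u\in Q\cap\beta$ have $\nu(D(u))=\gamma(a-j_1)$;
\item the same holds with $b$ in place of $a$;
\item for at least $E$ spare labels $u\in W\cap\beta$, the set $D(u)$ has measure $\gamma(b-a)$ and median $\gamma((a+b)/2-j_1)$.
\end{itemize}
These conditions no longer mention the frame of the shape. Fix $j_1$ and a box with the second property. A label fits $O(\ell^6)$ values of $a$ or $b$, or $O(\ell^{12})$ pairs $(a,b)$. So a random zone satisfies one of the conditions with probability $O(\ell^{-8}+\ell^{12}/h^3)<1/2$. A random group satisfies them, for some such box and some $j_1$, with probability at most $N^22^{-\ell^2}=o(1)$. The groups are independent. Hence half of them do so with probability at most $2^{-g}<p/4$, a contradiction.
\end{proofof}

\subsection{From small trees to forests with $n$ nodes}

\begin{proofof}{Theorem~\ref{thm:lower}}
The bound $\Omega(n\log d)$ follows from the argument of \cite{ABR05}, which we recall. Round $n$ down to a power of $4$. For each $j$ with $2\cdot4^j\le\min\{n,d\}$, take $n$ nodes forming disjoint paths with $2\cdot4^j$ nodes each. They get $n$ distinct labels. The labels of one path are pairwise related, so at most $2\cdot4^i$ of them occur in the $i$th forest. Thus the $j$th forest has at least $n-\sum_{i<j}n4^{i-j}\ge2n/3$ new labels.

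For the other term we may assume that $s$ is large. Take the largest power of two $h$ with $2^{ht_k}\le s/2$, and put $\rho=P_k/h^5$. Since $(F_{2k+2}-5)/(F_{2k+1}+1)\to\varphi$, a suitable $k$ gives $\rho=\Omega((\log s)^{\varphi-\eta})$.

We construct random forests $H_a$ with $x_a$ nodes such that every set of at most $\rho_ax_a$ labels hosts $H_a$ with probability at most $2^{-\pi_a}$, and such that $\log(\rho(x_a+1))\le\sqrt{\pi_a}$. The tree of Lemma~\ref{lem:hard}, padded with isolated nodes, gives $H_0$, with $\rho_0=\rho$ and $\pi_0=Y^5$.

Let $H_{a+1}$ consist of $c=\lceil2^{\sqrt{\pi_a}}\rceil$ independent copies of $H_a$, each below a new root. Put
\[
x_{a+1}=c(x_a+1),\qquad\pi_{a+1}=c,\qquad\rho_{a+1}=\rho_a(1-\pi_a^{-1/4})\,x_a/(x_a+1).
\]
Let $|W|\le\rho_{a+1}x_{a+1}$, and fix the labels of the $c$ roots. Each copy must use labels that the decoder places below its own root and below no other root. These sets are disjoint, so at least $c\pi_a^{-1/4}$ of them have size at most $\rho_ax_a$. Hence $W$ hosts $H_{a+1}$ with probability at most
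\[
|W|^c\,2^{-c\pi_a^{3/4}}\le2^{c(2\sqrt{\pi_a}+1-\pi_a^{3/4})}\le2^{-c}.
\]
The bound on $\log(\rho(x_a+1))$ is preserved, and $\rho_a\ge\rho/2$ for all $a$. The same calculation works for any smaller $c\ge1$.

Since $x_{a+1}\ge\pi_{a+1}\ge2^{\sqrt{\pi_a}}$, the size reaches $n$ after at most $\log^*n+O(1)$ steps. In the last step take $c=\lfloor n/(x_a+1)\rfloor$. The resulting forest has between $n/2$ and $n$ nodes, and depth at most $s/2+\log^*n+O(1)\le d$. No set of $\rho n/4$ labels hosts all its outcomes.
\end{proofof}

\section{Universal digraphs and universal posets for $\cF(n,d)$}

A digraph is {\em universal} for $\cF(n,d)$ if it contains the ancestry relation of every forest of the family as an induced subdigraph. As observed in \cite{KNR92}, such a digraph is the same thing as a decoder for labelings that give distinct nodes distinct labels. Our labelings have this property, so Theorems~\ref{thm:upper} and~\ref{thm:lower} give the following.

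\begin{corollary}
The smallest universal digraph for $\cF(n,d)$ has $\Theta(n\log d)$ vertices if $2\le d\le\log^*n$. It has $n(\log d)^{\varphi+o(1)}$ vertices if $2\log^*n\le d\le n$ and $d\to\infty$.
\end{corollary}

If we set $k^*=0$ in the proof of Theorem~\ref{thm:upper}, there are no tiny subtrees and the decoder only tests strict containment of sets. It then defines a partial order.

\begin{corollary}
For every fixed $\eta>0$, some poset with $O(n(\log d)^{\varphi+\eta})$ elements contains every forest of $\cF(n,d)$ as an induced suborder.
\end{corollary}

It remains open to determine the optimal label size up to an additive constant when $d\ge2\log^*n$.

\begin{thebibliography}{99}
\bibitem{AAKMT06} S.~Abiteboul, S.~Alstrup, H.~Kaplan, T.~Milo and T.~Rauhe. Compact labeling scheme for ancestor queries. {\em SIAM J. Comput.} 35, 2006.
\bibitem{ABR05} S.~Alstrup, P.~Bille and T.~Rauhe. Labeling schemes for small distances in trees. {\em SIAM J. Discrete Math.} 19, 2005.
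\bibitem{ADK17} S.~Alstrup, S.~Dahlgaard and M.~B.~T.~Knudsen. Optimal induced universal graphs and adjacency labeling for trees. {\em J. ACM} 64, 2017.
\bibitem{DKR15} S.~Dahlgaard, M.~B.~T.~Knudsen and N.~Rotbart. A simple and optimal ancestry labeling scheme for trees. {\em ICALP}, 2015. arXiv:1407.5011.
\bibitem{F02} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld and A.~Samorodnitsky. Monotonicity testing over general poset domains. {\em STOC}, 2002.
\bibitem{FK09} P.~Fraigniaud and A.~Korman. Compact ancestry labeling schemes for trees of small depth. arXiv:0902.3081, 2009.
\bibitem{FK16} P.~Fraigniaud and A.~Korman. An optimal ancestry labeling scheme with applications to XML trees and universal posets. {\em J. ACM} 63, 2016. arXiv:1611.02589.
\bibitem{GJL21} P.~Gawrychowski, W.~Janczewski and J.~{\L}opusza\'nski. Shorter labels for routing in trees. {\em SODA}, 2021. arXiv:2003.06691.
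\bibitem{KT17} D.~Kane and T.~Tao. A bound on partitioning clusters. {\em Electron. J. Combin.} 24, 2017.
\bibitem{KNR92} S.~Kannan, M.~Naor and S.~Rudich. Implicit representation of graphs. {\em SIAM J. Discrete Math.} 5, 1992.
\bibitem{KW82} D.~J.~Kleitman and K.~J.~Winston. On the number of graphs without 4-cycles. {\em Discrete Math.} 41, 1982.
\bibitem{Li26} H.~Li. A tight second-order lower bound for routing labels in trees. arXiv:2610.00310, 2026.
\bibitem{ST83} D.~D.~Sleator and R.~E.~Tarjan. A data structure for dynamic trees. {\em J. Comput. Syst. Sci.} 26, 1983.
\end{thebibliography}

\end{document}
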